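\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand\Pf{{\noindent \bf Proof: }}
\newcommand\done{\hfill $\blacksquare$ \vspace{0.15 in}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\Prob{\mathbf{P}}
\newcommand\calO{\mathcal{O}}
\newcommand\calT{\mathcal{T}}
\newcommand\calL{\mathcal{L}}
\newcommand\p{\mathfrak{p}}
\newcommand\fP{\mathfrak{P}}
\newcommand\dd{\mathrm{d}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\title[Quadratic recurrences with many prime divisors]
{A classification of the quadratic recurrences with a positive density of prime divisors}
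\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f \in \Q[x]$ be quadratic and $a_0 \in \Q$. We show that the primes dividing a non-zero term of the recurrence $a_n = f(a_{n-1})$ always have a natural density, and we determine exactly when it is positive: $f$ must be conjugate to $x^2$ or $x^2-2$, and the orbits of $a_0$ and $0$ must be infinite and must meet. Nothing is assumed about the critical orbit or the factorization of the iterates. The classification extends to polynomial translates of the recurrence, and to number fields under one explicit condition on $f$. It also holds for power and Chebyshev polynomials of every degree over every number field. For these maps the Galois groups of the iterates do not determine the answer, and we use a sieve by Kummer extensions instead. For example, the primes dividing some $2^{2^n}+k$ have density zero unless $|k|$ is one of $2, 4, 16, 256, \ldots$.
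\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, $f \in K[x]$ and $a_0 \in K$. The recurrence $a_n = f(a_{n-1})$ runs through the orbit $\{f^n(a_0) : n \geq 0\}$, where $f^n$ is the $n$th iterate of $f$. Quadratic examples include the Fermat numbers ($f = x^2-2x+2$), Sylvester's sequence ($f = x^2-x+1$) and the Lucas--Lehmer sequence ($f = x^2-2$). For non-zero $g \in K[x]$, put
$$P(g,f,a_0) = \{\text{$\p$ prime of $K$} : 0 < v_\p(g(f^n(a_0))) < \infty \text{ for some $n \geq 0$}\},$$
and write $P(f,a_0)$ when $g = x$. We measure a set $S$ of primes by its natural density
$$D(S) = \lim_{x \to \infty} \frac{\#\{\p \in S : N\p \leq x\}}{\#\{\p : N\p \leq x\}},$$
if the limit exists.

For linear recurrences one typically finds positive densities, as in the work of Hasse \cite{hasse} and Lagarias \cite{lagarias}. In the quadratic case, Odoni \cite{odoni} proved that the density is zero for $x^2-x+1$. Jones \cite[Theorems 1.1 and 1.2]{jones} proved the same for four infinite families of monic $f \in \Z[x]$. His criterion requires all $g \circ f^n$ to be irreducible, together with either a finite orbit for $0$ or a rigid divisibility property of the critical orbit. He conjectured that the density is zero whenever the iterates are irreducible and the critical orbit is infinite. He also observed that it can be positive, and Gottesman and Tang \cite{gt} studied examples of this kind.

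Later work enlarged the list of families. Hamblen, Jones and Madhu \cite{hjm} treat $P(x^d+c,a_0)$ for many $c$ over fields containing the $d$th roots of unity. Further quadratic cases appear in \cite{demark, mcdermott}, and Han and Tucker \cite{ht} prove large Galois image theorems for preperiodic base points. Gratton, Nguyen and Tucker \cite{gnt} deduce the monic case of Jones's conjecture from the $abc$ conjecture. These density results all bound $D(P(g,f,a_0))$ by the proportion of elements of the Galois group of $g \circ f^n$ that fix a root. That bound does not involve $a_0$.

Here we decide the question for every quadratic polynomial over $\Q$, and the answer does involve $a_0$. Conjugacy always means conjugacy by a linear polynomial. We say that the orbits of $a$ and $b$ {\em meet} if $f^i(a) = f^j(b)$ for some $i, j \geq 0$.

\begin{theorem} \label{mainone}
Let $f \in \Q[x]$ be quadratic, let $g \in \Q[x]$ be non-zero, and let $a_0 \in \Q$. Then $D(P(g,f,a_0))$ exists. It is positive if and only if both of the following hold:
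\begin{enumerate}
\item $f$ is conjugate to $x^2$ or $x^2-2$;
\item the orbit of $a_0$ is infinite and meets the orbit of a root of $g$.
\end{enumerate}
\end{theorem}

A quadratic $f \in K[x]$ is conjugate over $K$ to $x^2+c$ for a unique $c \in K$. Over a general number field we need the following condition:
\begin{equation} \label{star}
\text{$c = 0$, \ or \ $1 + 2/c$ is not an algebraic unit congruent to $1$ modulo $8$.} \tag{$*$}
\end{equation}

\begin{theorem} \label{maintwo}
Theorem \ref{mainone} remains true with $\Q$ replaced by any number field, provided that $f$ is conjugate to $x^2+c$ with $c$ satisfying \eqref{star}.
\end{theorem}

The only root of unity congruent to $1$ modulo $8$ is $1$. Thus \eqref{star} is automatic over $\Q$ and over imaginary quadratic fields, and Theorem \ref{maintwo} contains Theorem \ref{mainone}. The condition also holds for every algebraic integer $c$. We have not been able to remove it in general; see Section \ref{families}.

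For the two exceptional conjugacy classes our argument works in all degrees. Let $T_d$ be the Chebyshev polynomial, defined by $T_d(u+u^{-1}) = u^d+u^{-d}$.

\begin{theorem} \label{mainthree}
Let $K$ be a number field, and let $f \in K[x]$ be conjugate over $\overline{K}$ to $x^d$ or $\pm T_d$, where $d \geq 2$. Let $g \in K[x]$ be non-zero and $a_0 \in K$. Then $D(P(g,f,a_0))$ exists. It is positive if and only if the orbit of $a_0$ is infinite and meets the orbit of a root of $g$.
\end{theorem}

For instance, $f = (x-3)^2+3$ has $D(P(f,0)) = 1/3$ by \cite[Section 1]{jones}, so no bound independent of $a_0$ can be smaller than $1/3$. Yet the orbit $2^{2^n}+3$ of $a_0 = 5$ has a set of prime divisors of density zero.

The proof for $c \neq 0,-2$ does not attempt to compute the Galois group of $g \circ f^n$. We pass to a root $w$ of $g \circ f^n$, with $n$ large, and examine only a bounded number of levels of preimages of $w$. Section \ref{cosets} shows that few elements in any coset of the geometric monodromy group of $f^j$ have a fixed point. Section \ref{stable} bounds the number of conjugacy classes of such $w$, and shows that certain elements of $K(w)$ are not squares. In Section \ref{density} we deduce that the Galois group of $f^j - w$ contains the geometric monodromy group, which gives density zero. Theorem \ref{mainthree} is proved independently in Section \ref{special}, by comparing discrete logarithms modulo many auxiliary primes. Section \ref{families} gives examples.

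\section{Galois processes on cosets} \label{cosets}

In Sections \ref{cosets}--\ref{density} we take $f = x^2+c$ with $c \neq 0,-2$. Equivalently, $f(c) \neq -c$. Put $c_i = f^i(0)$ and $C = \{c_i : i \geq 1\}$.

Let $k = \overline{\Q}$ and let $t$ be transcendental. Write $V_n$ for the set of roots of $f^n - t$. Joining each $\alpha$ to $f(\alpha)$ makes $V_0 \cup \cdots \cup V_n$ a binary rooted tree $\calT_n$. The geometric monodromy group $M_n = \Gal(k(V_n)/k(t))$ is a subgroup of the $2$-group $\Aut(\calT_n)$.

The extension $k(V_n)/k(t)$ is unramified outside $\{c_1, \ldots, c_n, \infty\}$. Each field $k(\alpha)$ with $\alpha \in V_n$ is totally ramified over $\infty$, so the inertia group at $\infty$ is generated by a $2^n$-cycle $\omega$ on $V_n$. In particular $k(V_n)/k(\alpha)$ is unramified at $\infty$.

For non-zero $R \in k[x]$, call a root of odd multiplicity an {\em odd root}, and let $s(R)$ be the number of odd roots.

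\begin{lemma} \label{odd}
\mbox{}
\begin{enumerate}
\item If $j \geq 0$, $a \in k$, and $f^j - a$ is a square in $k[x]$, then $a = c$.
\item If $s(R) \geq 2$, then $s(R \circ f^j) \to \infty$ as $j \to \infty$.
\end{enumerate}
\end{lemma}

\Pf The odd roots of $R \circ f$ are the preimages of those odd roots of $R$ that differ from $c$. Hence $s(R \circ f) = 2s(R)-2$ if $c$ is an odd root of $R$, and $s(R \circ f) = 2s(R)$ otherwise. If $a \neq c$, this gives $s(f^j-a) \geq 2$ for all $j \geq 1$, which proves (1).

If (2) fails, then $s(R \circ f^j) = 2$ for all $j$, and $c$ is an odd root of every $R \circ f^j$. The even polynomial $R \circ f$ then has odd roots $\pm c$, so the odd roots of $R \circ f^2$ are the preimages of $-c$. Thus $f(c) = -c$, a contradiction. \done

\begin{lemma} \label{twovar}
For every $j \geq 0$, the polynomial $f^j(x) + f^j(y)$ is irreducible over $k(y)$.
\end{lemma}

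\Pf Assume $j \geq 1$, and let $u^2 = -c - f^j(y)$. By Lemma \ref{odd}, the field $L = k(y,u)$ is quadratic over $k(y)$. It suffices to show that $f^i - u$ is irreducible over $L$ for all $i$. We use the norm criterion of \cite[Section 4]{jones}. If $f^{i-1}-u$ is irreducible with root $\alpha$, then $\alpha - c$ has norm $\pm(c_i - u)$. So it is enough that no $c_i - u$ be a square in $L$.

Suppose $c_i - u = (A+Bu)^2$ with $A, B \in k(y)$. Then
$$A^2 + B^2u^2 = c_i, \qquad (A^2 - B^2u^2)^2 = c_i^2 - u^2 = f^j(y) + c_{i+1}.$$
By Lemma \ref{odd} we have $c_{i+1} = -c$, and hence $A^2 - B^2u^2 = \pm f^{j-1}(y)$. Therefore $2A^2 = c_i \pm f^{j-1}(y)$, and Lemma \ref{odd} gives $c_i = \pm c$. Now $f(c) = c_{i+1} = -c$, a contradiction. \done

For the trivial coset, the next result is known in much greater generality \cite{jonesimg, fr}. We need all cosets because the constant field may grow.

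\begin{proposition} \label{fpp}
For each $\epsilon > 0$ there is an $n$ such that, for every $\rho \in \Aut(\calT_n)$, the proportion of elements of $\rho M_n$ fixing a point of $V_n$ is less than $\epsilon$.
\end{proposition}

\Pf Fix $j \geq 2$ and $m \geq 1$. Let $\Lambda$ be the splitting field over $k(x)$ of
$$f^j(Y) - f^j(x) = (Y-x)\prod_{i=0}^{j-1} \bigl(f^i(Y) + f^i(x)\bigr),$$
and let $S$ be its Galois group. By Lemma \ref{twovar}, $S$ has exactly $j+1$ orbits on the roots, namely the sets of roots at a given distance from $x$ in the tree.

Let $\mathcal{R}$ be the finite set of monic, squarefree, non-constant polynomials in $k[x]$ that are squares in $\Lambda$. They have even degree, since $\Lambda/k(x)$ is unramified at $\infty$. By Lemma \ref{odd} we can choose $e_1 < \cdots < e_m$ so that
\begin{equation} \label{sparse}
\min_{R \in \mathcal{R}} s(R \circ f^{e_i}) > \sum_{l < i} \max_{R \in \mathcal{R}} s(R \circ f^{e_l}) \qquad (1 \leq i \leq m).
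\end{equation}
Put $n = e_m + j$. Given $\alpha \in V_n$, let $B_i \subseteq V_{n-e_i}$ be the set of roots of $f^j(Y) - f^{j+e_i}(\alpha)$. Let $S_i \cong S$ be the Galois group of $k(B_i)$ over $k(f^{e_i}(\alpha))$. We claim that the restriction map
\begin{equation} \label{restr}
\Stab_{M_n}(\alpha) \longrightarrow S_1 \times \cdots \times S_m
\end{equation}
is onto. If not, its image lies in a subgroup of index $2$, since the target is a $2$-group. Then some non-empty product $\prod_{i \in I} R_i(f^{e_i}(\alpha))$ with $R_i \in \mathcal{R}$ is a square in $k(\alpha)$. This contradicts \eqref{sparse}.

Now choose $\sigma \in \rho M_n$ uniformly at random, and let $X_i$ be its number of fixed points in $V_i$. For $i<n$, the element $\omega^{2^i}$ fixes $V_i$ pointwise and exchanges the two preimages of each point of $V_i$. Hence $X_{i+1}(\sigma) + X_{i+1}(\sigma\omega^{2^i}) = 2X_i(\sigma)$, and $X_0, \ldots, X_n$ is a non-negative martingale with $X_0 = 1$. Doob's maximal inequality gives
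$$\Prob\bigl(\max_i X_i \geq j+1\bigr) \leq \frac{1}{j+1}.$$

Each $\alpha \in V_n$ is fixed with probability $2^{-n}$. Conditionally on this event, $\sigma$ is uniform on a coset $\sigma_0 \Stab_{M_n}(\alpha)$, where $\sigma_0$ is a tree automorphism fixing $\alpha$. Since \eqref{restr} is onto, the restrictions of $\sigma$ to the $B_i$ are independent, and the $i$th is uniform on $\sigma_0 S_i$.

The automorphism $\sigma_0$ preserves each of the $j+1$ orbits of $S_i$. So the mean number of fixed points on $\sigma_0 S_i$ is $j+1$, and some element of this coset has at least that many. The conditional probability that $\max_i X_i \leq j$ is therefore at most $(1 - 1/\#S)^m$. Summing over $\alpha$, we obtain
$$\Prob(X_n > 0) \leq \frac{1}{j+1} + \left(1 - \frac{1}{\#S}\right)^m.$$
Take $j$ large, and then $m$ large. \done

\section{Irreducibility along backward orbits} \label{stable}

Let $K$ be a number field containing $c$. A {\em branch} above $\beta$ is a sequence $(\alpha_n)_{n \geq 0}$ with $\alpha_0 = \beta$ and $f(\alpha_{n+1}) = \alpha_n$. Call $u \in \overline{K}$ {\em stable} if $f^n - u$ is irreducible over $K(u)$ for all $n$. Preimages of a stable point are stable. A branch above $\beta \in K$ contains a stable point if and only if $[K(\alpha_n):K] \gg 2^n$.

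We begin with a ramification argument of the type used in \cite{hjm, jl}.

\begin{lemma} \label{halve}
Let $E$ be a finite extension of $\Q_p$ containing $c$, with valuation $v$. Let $(z_n)$ be a branch of periodic points in $E$ with $v(2z_n) > 0$ for all $n$. Let $(\alpha_n)$ be a branch with $\alpha_0 \in E$, and put $y_n = \alpha_n - z_n$. Suppose that $y_0 \neq 0$ and $v(y_0) \neq 0$. Then for all large $n$ we have $v(y_n) = v(y_{n-1})/2 \neq 0$, and $E(\alpha_n)/E(\alpha_{n-1})$ is a ramified quadratic extension.
\end{lemma}

\Pf We have $y_n(y_n + 2z_n) = y_{n-1}$. Choose $\lambda > 0$ with $v(2z_n) \geq \lambda$ for all $n$. If $v(y_{n-1}) \geq 2\lambda$, then $\lambda \leq v(y_n) \leq v(y_{n-1}) - \lambda$. If $v(y_{n-1}) < 2\lambda$, then $v(y_n) = v(y_{n-1})/2$. The second alternative therefore holds from some point on, with $v(y_n) \neq 0$. So the ramification index of $E(\alpha_n)/E$ is $\gg 2^n$, and the last assertion follows. \done

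\begin{proposition} \label{evstab}
Suppose that $c$ satisfies \eqref{star} and that $\beta \in K$ is not periodic. Then there is an $m$ such that every point of $f^{-m}(\beta)$ is stable.
\end{proposition}

\Pf By K\"onig's lemma it suffices to show that every branch above $\beta$ contains a stable point. By \eqref{star}, either $v(2/c) < v(8)$ at some place $v \mid 2$, or $v(c+2) \neq v(c)$ at some finite place $v \nmid 2$. Fix an embedding $\overline{K} \subset \overline{K_v}$.

{\em Case 1: $v \mid 2$ and $v(4c) > 0$.} Let $E$ be a finite extension of $K_v$ containing a fixed point $\zeta$ of $f$. The equation $(2\zeta)^2 - 2(2\zeta) + 4c = 0$ shows that $v(2\zeta) > 0$. If $v(\beta - \zeta) < 0$, apply Lemma \ref{halve} with $z_n = \zeta$.

Otherwise $\beta \in \zeta + \calO_E$. Since $f(\zeta + y) = \zeta + y^2 + 2\zeta y$, the map $f$ permutes the finitely many residue discs of $\zeta + \calO_E$. It is a strict contraction on each of them, because $f(x) - f(x') = (x-x')(x+x')$. Hence each disc contains exactly one periodic point. Apply Lemma \ref{halve} with $z_0$ the periodic point in the disc of $\beta$.

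{\em Case 2: $v \nmid 2$, and $c$ reduces to $0$ or $-2$ in the residue field $\F_q$.} If $v(\beta) < 0$, then $v(\alpha_n) = 2^{-n}v(\beta)$ and we are done. If $c$ and $\beta$ both reduce to $0$, apply Lemma \ref{halve} to the fixed point reducing to $0$.

In the remaining cases the reduction of a branch has the form $\bar\alpha_n = u_n$ (if $\bar c = 0$) or $\bar\alpha_n = u_n + u_n^{-1}$ (if $\bar c = -2$). Here $u_n \in \overline{\F}_q^{\,*}$ and $u_{n+1}^2 = u_n$. If some $u_n$ has even order, then the order doubles at each later step. The inequality $v_2(q^r - 1) \leq v_2(r) + v_2(q^2-1)$ then gives $[\F_q(\bar\alpha_n):\F_q] \gg 2^n$, so the branch contains a stable point.

If every $u_n$ has odd order, then every $\bar\alpha_n$ is periodic and non-zero. A point has at most one periodic preimage, so the reduced branch is determined by $\bar\beta$. Since $\bar\alpha_n \neq -\bar\alpha_n$, the branch itself is determined too.

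Thus at most one branch above $\beta$ has no stable point. The set of such branches is preserved by $\Gal(\overline{K}/K)$, so such a branch would lie in $K$. Its terms have bounded height, so two of them would coincide by Northcott's theorem. This would make $\beta$ periodic. \done

For a finite non-empty set $I \subseteq C$, put $R_I(x) = \prod_{a \in I}(x-a)$. The rest of this section proves the following.

\begin{proposition} \label{nonsquare}
Suppose that $c$ satisfies \eqref{star} and that $\beta \in K$ is not periodic. Fix a branch $(\alpha_n)$ above $\beta$ and a finite non-empty $I \subseteq C$. Then for all large $n$, the element $R_I(\alpha_n)$ is not a square in $K(\alpha_n)$.
\end{proposition}

{\bf \noindent Proof when $C$ is infinite:} By Proposition \ref{evstab} we may replace $(K,\beta)$ by $(K(\alpha_m),\alpha_m)$ and assume that $\beta$ is stable. Write $I = \{c_i : i \in J\}$. For $n \geq 3$, the norm of $R_I(\alpha_n)$ to $K$ is
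$$\prod_{i \in J} (c_{n+i} - \beta) = Q(c_{n-2}), \qquad \text{where } Q = \prod_{i \in J} (f^{i+2} - \beta).$$
The polynomial $Q$ is a product of distinct irreducible polynomials and has degree at least $8$. So the curve $y^2 = Q(x)$ has genus at least $2$, and it has finitely many $K$-points by Faltings' theorem \cite{faltings}. The $c_{n-2}$ are distinct, so the norm is a square for only finitely many $n$. \done

Suppose from now on in this section that $C$ is finite. Then $c$ is an algebraic integer, and Case 1 above applies at any place $v \mid 2$. Normalize $v(2) = 1$, and take $E$ to contain $\sqrt{-1}$ as well as $\zeta$. Now $\zeta + \calO_E = \calO_E$. Keep the notation $z_n, y_n$, and put $L_n = E(\alpha_n)$. For large $n$, let $\iota$ denote the non-trivial automorphism of $L_n/L_{n-1}$, so that $\iota\alpha_n = -\alpha_n$.

\begin{lemma} \label{wild}
As $n \to \infty$, the following hold.
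\begin{enumerate}
\item If $Q \in \calO_E[x]$ has non-zero reduction, then $v(Q(\alpha_n)) \to 0$.
\item We have $v(\iota s/s - 1) \geq 1 - o(1)$, uniformly for $s \in L_n^*$.
\end{enumerate}
\end{lemma}

\Pf Let $a \in \overline{E}$ with $v(a) \geq 0$. The valuations $v(z_n - a)$ are non-negative and take finitely many values, while $0 \neq v(y_n) \to 0$. Hence $v(\alpha_n - a) \to 0$. Up to a unit, $Q$ is a product of such factors $x - a$ and of factors $1 - ax$ with $v(a) > 0$. This proves (1).

For (2), we may replace $E$ by a later field of the tower and renumber, so that the conclusion of Lemma \ref{halve} holds for all $n \geq 1$. Let $\calO_n$ be the ring of integers of $L_n$, and let $\pi_n$ be a uniformizer. The different of $L_n/L_{n-1}$ has valuation $\delta_n = v(\iota\pi_n - \pi_n)$. That of $L_n/E$ has valuation $\Delta_n = \delta_1 + \cdots + \delta_n$. Every $s \in L_n^*$ is a power of $\pi_n$ times a unit of $\calO_n = \calO_{n-1}[\pi_n]$, so $v(\iota s/s - 1) \geq \delta_n - v(\pi_n)$. It therefore suffices to prove that $\delta_n \to 1$.

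Put $w_n = y_n^{\pm 1}$, with the sign chosen so that $v(w_n) > 0$. Then $v(w_n) = m\,v(\pi_n)$ for a fixed integer $m \geq 1$. According to the sign,
\begin{equation} \label{wrec}
w_{n-1} = w_n^2 + 2z_nw_n \qquad \text{or} \qquad w_{n-1} = \frac{w_n^2}{1 + 2\zeta w_n}.
\end{equation}
Let $\lambda_n = v(\iota w_n - w_n)$. In the two cases it equals $v(2\alpha_n)$ and $v(2w_n)$ respectively. Thus $\lambda_n \to 1$, and $\lambda_n \geq \delta_n$ because $w_n$ is integral.

We use the modules of differentials $\Omega_n = \Omega_{\calO_n/\calO_E}$, as in \cite{fontaine}. The module $\Omega_n$ is generated by $\dd\pi_n$, and its annihilator is the different of $L_n/E$. For $N<n$ the map $\Omega_N \to \Omega_n$ is injective. Indeed, $\calO_n$ is free over $\calO_N$, and lengths add in the exact sequence $\calO_n \otimes \Omega_N \to \Omega_n \to \Omega_{\calO_n/\calO_N} \to 0$ by transitivity of the different.

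By \eqref{wrec}, $\dd w_{n-1}$ is $\dd w_n$ times an element of valuation $\lambda_n$. Suppose that $\dd w_N \neq 0$ for some $N$. Then $\lambda_{N+1} + \cdots + \lambda_n < \Delta_n$ for all $n > N$. So the series $\sum (\lambda_n - \delta_n)$ of non-negative terms converges, and $\delta_n \to 1$ as required.

It remains to rule out that $\dd w_n = 0$ for all $n$. Write $w_n = \sum_{i < 2^n} b_i\pi_n^i$ with $b_i \in \calO_E$. The non-zero terms have distinct valuations, so $b_m$ is a unit once $2^n > m$. The non-zero terms of $\sum ib_i\pi_n^{i-1}$ also have distinct valuations. Hence $\dd w_n = 0$ implies $\Delta_n \leq v(m\pi_n^{m-1})$. So $\Delta_n$ is bounded, and $\delta_n \to 0$.

We now show by induction on $j$ that, for large $n$, there are $x_n \in \calO_{n-j}$ with $\liminf v(w_n - x_n) > 0$. For $j = 0$ take $x_n = w_n$. Given such $x_n$, write $x_n = x_n' + x_n''\pi_{n-j}$ with $x_n', x_n'' \in \calO_{n-j-1}$. Let $\tau \in \Gal(\overline{E}/L_{n-j-1})$ be non-trivial on $L_{n-j}$. By \eqref{wrec} we have $w_n^{2^{j+1}} \equiv w_{n-j-1} \pmod 2$, so $v(\tau w_n - w_n) \geq 2^{-j-1}$. Therefore
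$$v(x_n'') + \delta_{n-j} = v(\tau x_n - x_n) \geq \min\{2^{-j-1}, v(w_n - x_n)\}.$$
This gives $\liminf v(x_n'') > 0$, so the $x_n'$ serve for $j+1$.

Since $v(w_n) \to 0$, we get $v(w_n) = v(x_n) \in v(L_{n-j}^*)$ for large $n$. Thus $2^j \mid m$ for every $j$, which is absurd. \done

{\bf \noindent Proof of Proposition \ref{nonsquare} when $C$ is finite:} Call a non-empty $I \subseteq C$ {\em bad} if $R_I(\alpha_n)$ is a square in $L_n$ for infinitely many $n$. We show that there are no bad sets.

The norm of $\alpha_n - a$ to $L_{n-1}$ is $f(a) - \alpha_{n-1}$. So if $I$ is bad, the set of points with exactly one preimage in $I$ is bad or empty. The map $f$ is injective on $C$, except possibly for one pair $\{z,-z\}$ with $z$ periodic and $-z$ not periodic. By iterating, we reach a bad set that either consists of periodic points or equals $\{z,-z\}$.

Suppose first that $I$ consists of periodic points, and put $R = R_I$. If $R(\alpha_n) = s^2$, then by Lemma \ref{wild}(2),
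$$\frac{R(-\alpha_n)}{R(\alpha_n)} - 1 = \left(\frac{\iota s}{s} - 1\right)\left(\frac{\iota s}{s} + 1\right)$$
has valuation at least $2 - o(1)$. On the other hand, the points of $I$ lie in distinct residue discs, so $R$ and $R'$ have non-zero reductions. Moreover $R(-x) - R(x) \equiv -2xR'(x) \pmod 4$. By Lemma \ref{wild}(1) the valuation is $1 + o(1)$, a contradiction.

Suppose next that $I = \{z,-z\}$, with $-z = c_r$. We claim that $v(z) < 1$. Otherwise $0$, $z$ and $c_r$ lie in one residue disc. This disc is preserved by $f^r$, so $f^r(z) = z$. Then
$$1 + v(z) = v(f^r(z) - f^r(0)) \geq v(f(z) - f(0)) = 2v(z),$$
with strict inequality if $r > 1$. Hence $r = 1$, so $z = -c$ is fixed and $f(c) = -c$. This proves the claim.

Now $\theta = (\alpha_n+z)/(\alpha_n-z)$ is a square in $L_n$ for infinitely many $n$, say $\theta = (1+s)^2$. The element $s(s+2) = \theta - 1$ has valuation $1 + v(z) + o(1)$, which is less than $2$ for large $n$. So $v(s) = (1+v(z))/2 + o(1)$. By Lemma \ref{wild}(2),
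$$v(\iota\theta - \theta) = v(\iota s - s) + v\bigl(\iota s - s + 2(1+s)\bigr) \geq 2 + \frac{1+v(z)}{2} - o(1).$$
But $\iota\theta - \theta = -4z\alpha_n/(\alpha_n^2 - z^2)$ has valuation $2 + v(z) + o(1)$. This forces $v(z) \geq 1$, contrary to the claim. \done

\section{Density results} \label{density}

We shall use the following change of field several times. Let $h \in K[x]$ be irreducible with root $w$. For all but finitely many $\p$, each root of $h$ modulo $\p$ is the residue of $w$ at a prime of $K(w)$ that lies above $\p$ and has the same norm. Both fields have asymptotically $x/\log x$ primes of norm at most $x$. So an upper density bound for the primes of $K(w)$ obtained in this way is also a bound for the primes $\p$ below them.

For $\beta \in K$, let $\eta_n(K,\beta)$ be the density of primes of $K$ modulo which $f^n - \beta$ has a root. By the Chebotarev density theorem, it is the proportion of elements of the Galois group of $f^n - \beta$ that fix a root. It is non-increasing in $n$.

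\begin{theorem} \label{zero}
If $c \neq 0,-2$ satisfies \eqref{star} and $\beta \in K$ is not periodic, then $\eta_n(K,\beta) \to 0$.
\end{theorem}

\Pf Take $m$ as in Proposition \ref{evstab}, and choose one branch through each point of $f^{-m}(\beta)$. Call their number $r$. For $n \geq m$, every root of $f^n - \beta$ is conjugate over $K$ to the $n$th term of one of these branches. If these terms are $w_1, \ldots, w_r$, the change of field gives
\begin{equation} \label{union}
\eta_{n+j}(K,\beta) \leq \sum_{i=1}^r \eta_j(K(w_i), w_i) \qquad (j \geq 0).
\end{equation}

Let $\epsilon > 0$, and let $j$ be the level supplied by Proposition \ref{fpp}. Each quadratic subextension of $k(V_j)/k(t)$ is generated by $\sqrt{R_I(t)}$ for some non-empty $I \subseteq \{c_1, \ldots, c_j\}$. Choose a finite extension $K'/K$ so that $K'(V_j)$ contains these square roots and has Galois group $M_j$ over $K'(t)$. By Proposition \ref{nonsquare}, applied over $K'$, we can choose $n$ so that none of these $R_I(w_i)$ is a square in $K'(w_i)$.

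Let $w$ be one of the $w_i$; enlarging $n$, we may assume $w \notin \{c_1, \ldots, c_j\}$. Specializing $t$ to $w$ identifies $\calT_j$ with the tree of preimages of $w$. The Galois group of $f^j - w$ over $K'(w)$ becomes a decomposition group in $M_j$. By the choice of $n$, it lies in no subgroup of index $2$, so it equals the $2$-group $M_j$. (This Frattini argument goes back to \cite{stoll}; see also \cite{bgjt}.)

The Galois group of $f^j - w$ over $K(w)$ is therefore a union of cosets of $M_j$ in $\Aut(\calT_j)$. Proposition \ref{fpp} gives $\eta_j(K(w),w) < \epsilon$. By \eqref{union}, we have $\eta_{n+j}(K,\beta) < r\epsilon$, and $r$ does not depend on $\epsilon$. \done

{\bf \noindent Proof of Theorems \ref{mainone} and \ref{maintwo}:} Conjugating $f$, and changing $g$ and $a_0$ accordingly, we may take $f = x^2+c$. The cases $c = 0,-2$ belong to Theorem \ref{mainthree}, which is proved in the next section. For other $c$ we must show that the density is zero. We may assume that $a_0$ has infinite orbit, since otherwise $P(g,f,a_0)$ is finite. Applying the change of field to each irreducible factor of $g$, we may also assume that $g = x - \beta$ with $\beta \in K$.

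Suppose that $\beta$ is not periodic, and fix $N$. Only finitely many primes divide the non-zero terms $f^n(a_0) - \beta$ with $n < N$. Hence $f^N - \beta$ has a root modulo all but finitely many $\p \in P(g,f,a_0)$. The upper density is thus at most $\eta_N(K,\beta)$, and Theorem \ref{zero} applies.

Suppose that $\beta$ lies in a cycle $Z$. Given $\p \in P(g,f,a_0)$, let $n$ be minimal such that $f^n(a_0)$ is congruent to a point of $Z$. For all but finitely many $\p$ we have $n \geq 1$. Then $f^{n-1}(a_0) \equiv -z$ for some $z \in Z$ with $-z \notin Z$. The point $-z$ is not periodic and is not in the orbit of $a_0$. So $\p \in P(x+z,f,a_0)$, and these finitely many sets have density zero by the previous paragraph. \done

\section{Power and Chebyshev polynomials} \label{special}

For these maps we must study the congruence $a^{d^n} \equiv b$. It forces the discrete logarithm of $b$ to the base $a$ to be a power of $d$ modulo every prime $\ell$ dividing the order of $a$. We show that, unless the orbits meet, almost every prime violates these conditions.

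We need two facts. The first is a case of the main theorem of Perucca \cite{perucca}.

\begin{theorem} \label{orders}
Let $L$ be a number field, let $b \in L^*$ have infinite order, and let $M \geq 1$. The primes modulo which the order of $b$ is divisible by $M$ include a set of positive Dirichlet density. So do the primes modulo which the order is prime to $M$.
\end{theorem}

The second is standard Kummer theory. If $\Gamma_0 \subset L^*$ is free abelian of rank $r$, and $n$ is a product of distinct sufficiently large primes, then
\begin{equation} \label{kummer}
[L(\mu_n, \Gamma_0^{1/n}) : L] = \varphi(n)n^r.
\end{equation}
Indeed, $\Gamma_0/\Gamma_0^\ell$ injects into $L^*/L^{*\ell}$ for large $\ell$, by the $S$-unit theorem. When $\mu_\ell \not\subset L$, an element that is not an $\ell$th power in $L$ does not become one in an abelian extension.

The following lemma is a form of a theorem of Schinzel \cite{schinzel}.

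\begin{lemma} \label{notpower}
Let $d \geq 2$ be an integer, and let $\rho \in \Q$ not be of the form $d^i$ with $i \in \Z$. Then $\sum 1/\ell$ diverges over the primes $\ell$ modulo which $\rho$ is not a power of $d$.
\end{lemma}

\Pf We may assume $\rho \neq 0$. Suppose that $\rho$ and $d$ are multiplicatively independent, and fix a large prime $r$. By \eqref{kummer} and the Chebotarev density theorem, $d$ is an $r$th power and $\rho$ is not, modulo a positive density of primes $\ell$.

Otherwise $d = e^j$ and $\rho = \pm e^i$, for integers $e \geq 2$, $j \geq 1$ and $i$. If $j \nmid i$, take $\ell$ such that $2j$ divides the order of $e$; then $\rho^2$ is not a power of $d^2$ modulo $\ell$. If $j \mid i$, then $-\rho$ is a power of $d$, and we take odd $\ell$ such that $d$ has odd order. Theorem \ref{orders} supplies enough $\ell$ in both cases. \done

Let $L/K$ be a finite Galois extension. Call a set of primes of $L$ {\em negligible} if the primes of $K$ below them have density zero.

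\begin{lemma} \label{sieve}
Let $\Gamma \subset L^*$ be a finitely generated group, and let $w \geq 1$ be a multiple of the number of roots of unity in $L$. Suppose that $\Gamma^w$ is stable under $\Gal(L/K)$, and that $\sigma_0 \in \Gal(L/K)$ acts on it by $\gamma \mapsto \gamma^\varepsilon$, where $\varepsilon = \pm 1$.

Let $\calL$ be a set of primes with $\sum_{\ell \in \calL} 1/\ell = \infty$. For each $\ell \in \calL$, let $H_\ell \subseteq \Hom(\Gamma, \F_\ell)$ be stable under multiplication by $\F_\ell^*$ and contain at least a quarter of all the homomorphisms. Then, outside a negligible set, every prime $\fP$ of $L$ with Frobenius $\sigma_0$ has the following property: for some $\ell \in \calL$, some $\kappa \in H_\ell$ factors through reduction modulo $\fP$.
\end{lemma}

\Pf Let $n$ be a product of distinct large primes from $\calL$, and put $N = L(\mu_n, (\Gamma^w)^{1/n})$. This field is Galois over $K$. Let $\sigma \in \Gal(N/K)$ extend $\sigma_0$, and call $\ell \mid n$ {\em active} if $\sigma$ acts on $\mu_\ell$ by $\zeta \mapsto \zeta^\varepsilon$. For active $\ell$ and $\gamma \in \Gamma$, put
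$$\kappa_\ell(\gamma) = \sigma(y)/y^\varepsilon \in \mu_\ell, \qquad \text{where } y^\ell = \gamma^w.$$
This does not depend on the choice of $y$. Identifying $\mu_\ell$ with $\F_\ell$, we obtain $\kappa_\ell \in \Hom(\Gamma,\F_\ell)$.

Choose $\sigma$ uniformly among the extensions of $\sigma_0$. By \eqref{kummer}, the data attached to different $\ell$ are independent. Each $\ell$ is active with probability $1/(\ell-1)$, and then $\kappa_\ell$ is uniformly distributed. Let $\Sigma$ be the set of $\sigma$ for which no active $\ell$ has $\kappa_\ell \in H_\ell$. Then
$$\frac{\#\Sigma}{[N:L]} \leq \prod_{\ell \mid n} \left(1 - \frac{1}{4\ell}\right).$$
Conjugation by $\Gal(N/L)$ multiplies each $\kappa_\ell$ by a non-zero scalar, so it preserves $\Sigma$. Thus $\Sigma$ has at most $[L:K]$ conjugates in $\Gal(N/K)$. By the Chebotarev density theorem, the same product bounds the density of primes of $K$ having a Frobenius element in $\Sigma$. The product can be made arbitrarily small.

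Finally, let $\sigma \notin \Sigma$ be the Frobenius element at a prime of $N$ above $\fP$, and let $q$ be the norm of $\fP \cap K$. Some active $\ell$ has $\kappa_\ell \in H_\ell$. Apart from finitely many $\fP$, we have $q \equiv \varepsilon \pmod \ell$ and $\kappa_\ell(\gamma) \equiv \gamma^{w(q-\varepsilon)/\ell}$. So $\kappa_\ell$ factors through reduction. \done

\begin{proposition} \label{mult}
Let $d \geq 2$ and $a, b \in L^*$, with $a$ of infinite order. Suppose that $a^w + a^{-w}$ and $b^w + b^{-w}$ lie in $K$ for some $w \geq 1$. If $a^{d^i} \neq b^{d^j}$ for all $i, j \geq 0$, then the set of primes $\fP$ such that
\begin{equation} \label{hit}
a^{d^n} \equiv b \pmod{\fP} \quad \text{for some $n \geq 0$}
\end{equation}
is negligible.
\end{proposition}

\Pf Put $\Gamma = \langle a,b \rangle$, and replace $w$ by a multiple so that it is as in Lemma \ref{sieve}. Each element of $\Gal(L/K)$ sends $a^w$ to $a^{\pm w}$ and $b^w$ to $b^{\pm w}$. Suppose that $\fP$ satisfies \eqref{hit}, and that its Frobenius $\sigma_0$ sends $a^w$ to $a^{\varepsilon w}$. Then $\sigma_0(b^w) \equiv b^{\varepsilon w}$, and this is an equality for all but finitely many $\fP$. So it suffices to treat primes with a fixed Frobenius $\sigma_0$ to which Lemma \ref{sieve} applies.

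If $\kappa \in \Hom(\Gamma,\F_\ell)$ factors through reduction, then \eqref{hit} implies
\begin{equation} \label{logs}
\kappa(b) = d^n\kappa(a).
\end{equation}
In each case below we discard finitely many small $\ell$.

{\em Case 1: $\Gamma$ has rank $2$.} Let $\calL$ consist of the primes $\ell \equiv 1 \pmod{4d}$, so that $d$ is a square modulo $\ell$. Let $H_\ell$ consist of the $\kappa$ for which $\kappa(a)\kappa(b)$ is a non-square. These form a proportion $(\ell-1)^2/2\ell^2 \geq 1/4$, and none satisfies \eqref{logs}. Lemma \ref{sieve} finishes this case.

Otherwise $b^t = a^s$ for integers $t \geq 1$ and $s$. Put $\rho = s/t$, and let $H_\ell$ consist of the $\kappa$ with $\kappa(a) \neq 0$.

{\em Case 2: $\rho$ is not an integral power of $d$.} For $\kappa \in H_\ell$, equation \eqref{logs} gives $\rho \equiv d^n \pmod \ell$. Apply Lemma \ref{sieve} with the primes from Lemma \ref{notpower}.

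{\em Case 3: $\rho$ is an integral power of $d$.} Then $b^{d^j} = \zeta a^{d^i}$ for some $i, j \geq 0$ and some root of unity $\zeta \in \Gamma$. Increasing $i$ and $j$ together, we may assume that the order of $\zeta$ is prime to $d$. By hypothesis $\zeta \neq 1$. Let $r$ be a prime dividing its order. From \eqref{hit} we get
\begin{equation} \label{twist}
a^{d^{n+j} - d^i} \equiv \zeta \pmod{\fP}.
\end{equation}

Fix $h \geq 1$, let $q$ be the norm of $\fP \cap K$, and suppose that $q \not\equiv \varepsilon \pmod{r^h}$. The order of $a$ modulo $\fP$ divides $w(q-\varepsilon)$, so its $r$-part divides $r^{h'}$, where $h' = h + v_r(w)$. Let $M$ be the order of $d$ modulo $r^{h'}$. Let $\calL$ consist of the primes modulo which the order of $d$ is divisible by $M$.

By Theorem \ref{orders} and Lemma \ref{sieve}, outside a negligible set some $\kappa \in H_\ell$ with $\ell \in \calL$ factors through reduction. As $\kappa(\zeta) = 0$, congruence \eqref{twist} gives $d^{n+j} \equiv d^i \pmod \ell$. Hence $n + j \equiv i \pmod M$, and so $r^{h'}$ divides $d^{n+j} - d^i$. The left side of \eqref{twist} then has order prime to $r$. This can happen for only finitely many $\fP$.

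The remaining primes of $K$ satisfy $q \equiv \varepsilon \pmod{r^h}$, so their density is at most $1/[K(\mu_{r^h}):K]$. Now let $h \to \infty$. \done

{\bf \noindent Proof of Theorem \ref{mainthree}:} We may assume that $a_0$ has infinite orbit. Then only finitely many terms $g(f^n(a_0))$ vanish. So, up to a finite set, $P(g,f,a_0)$ is the union of the corresponding sets for the irreducible factors of $g$.

Put $e = d^2$. The polynomial $f^2$ is conjugate to $x^e$ or $T_e$. Hence $f^2(\psi(u)) = \psi(u^e)$, where
$$\psi(u) = \lambda u + \nu \qquad \text{or} \qquad \psi(u) = \lambda(u + u^{-1}) + \nu.$$
The top three coefficients of $f^2$ show that $\nu \in K$ and $\lambda^{e-1} \in K$, and that $\lambda^2 \in K$ in the second case. With $w = 2(e-1)$, it follows that $u^w + u^{-w} \in K(\psi(u))$ for all $u \neq 0$.

Let $\beta$ be a root of $g$ whose orbit does not meet that of $a_0$. We claim that its minimal polynomial contributes a set of density zero. By the change of field in Section \ref{density}, we may assume that $\beta \in K$. In the power case, $\beta = \nu$ contributes only finitely many primes. Otherwise write $\beta = \psi(b)$ with $b \neq 0$.

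Treat the even and odd terms of the orbit separately, writing $a_0$ or $f(a_0)$ as $\psi(a)$. Then $a$ is non-zero and of infinite order. Apart from finitely many primes, $\psi(a^{e^n}) \equiv \psi(b)$ means that $a^{e^n} \equiv b$, or, in the Chebyshev case, that $a^{e^n} \equiv b^{\pm 1}$. The claim follows from Proposition \ref{mult}, with $e$ in place of $d$.

We may therefore discard these factors of $g$. If none remains, the density is zero. Otherwise let $\beta$ be a remaining root, with $f^i(a_0) = f^j(\beta)$. For $n > i$ we have $f^n(a_0) = f^{n-i+j}(\beta)$. So, with finitely many exceptions, a prime divides a non-zero $f^n(a_0) - \beta$ if and only if $\beta$ is periodic modulo that prime. If $\beta = \psi(b)$, this says that the order of $b$ is prime to $d$.

Let $B$ be the finite set of all conjugates over $K$ of the $b$ that arise. Its elements have infinite order. Let $L/K$ be a finite Galois extension containing $B$ and $\lambda$. Up to density zero, $P(g,f,a_0)$ is the set of $\p$ such that some $b \in B$ has order prime to $d$ modulo a prime $\fP \mid \p$ of $L$.

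This set has a density. Indeed, exclude those $\p$ with $N\p^{[L:K]} \equiv 1 \pmod{r^h}$ for some prime $r \mid d$. Their density tends to $0$ as $h \to \infty$. For the other $\p$, the order of $b$ is prime to $d$ if and only if $b$ is a $d^h$th power modulo $\fP$. Whether this holds for some $b \in B$ depends only on the Frobenius class of $\p$ in $L(\mu_{d^h}, B^{1/d^h})$. By the Chebotarev density theorem, the upper and lower densities agree. They are positive by Theorem \ref{orders}. \done

\section{Consequences for particular families} \label{families}

In the setting of \cite{jones}, Theorem \ref{mainone} takes the following form.

\begin{corollary} \label{monic}
Let $f \in \Z[x]$ be monic and quadratic, and let $a_0 \in \Z$. Then $D(P(f,a_0)) > 0$ if and only if $f$ is $(x-k)^2+k$ or $(x-k)^2+k-2$ for some $k \in \Z$, and the orbit of $0$ is infinite and meets that of $a_0$. In that case the density equals the density of primes modulo which $0$ is periodic.
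\end{corollary}

\Pf Write $f = (x-k)^2 + k + c$ with $2k \in \Z$, so that $f$ is conjugate to $x^2+c$. If $c \in \{0,-2\}$, then $k^2 + k \in \Z$, and hence $k \in \Z$. Now apply Theorem \ref{mainone}. The last assertion was shown in the proof of Theorem \ref{mainthree}. \done

In particular the density is zero for every orbit of $x^2-1$, $x^2+2x-1$ and $x^2-2x+1$. These are the polynomials excluded from the four families in \cite[Theorem 1.2]{jones}.

\begin{corollary}
Let $k \in \Z$. The primes dividing a non-zero number of the form $2^{2^n}+k$ have positive density if $|k| = 2^{2^m}$ for some $m \geq 0$, and density zero otherwise.
\end{corollary}

\Pf Apply Theorem \ref{mainthree} with $f = x^2$, $g = x+k$ and $a_0 = 2$. \done

\begin{corollary}
For each number field $K$, the classification of Theorem \ref{mainone} holds for all monic quadratic $f \in \calO_K[x]$ outside finitely many conjugacy classes.
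\end{corollary}

\Pf Here $4c \in \calO_K$. If \eqref{star} fails, then $4c$ and $4c+8$ are both units. The equation $u' - u = 8$ has finitely many solutions in units of $\calO_K$, by Siegel's theorem. \done

Condition \eqref{star} does fail for some $c$, such as $c = -1 + \sqrt{17}/4$. It entered only through Proposition \ref{evstab}, where it provides a single place at which the degrees along branches can be seen to grow. Proving that proposition for the remaining $c$, which is a case of the eventual stability conjecture of \cite{jl}, would establish the following.

\begin{conjecture}
Theorem \ref{maintwo} holds without condition \eqref{star}.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{bgjt} R. L. Benedetto, D. Ghioca, J. Juul and T. J. Tucker, {\em Specializations of iterated Galois groups of PCF rational functions}, Math. Ann. (2025).

\bibitem{demark} D. DeMark, W. Hindes, R. Jones, M. Misplon, M. Stoll and M. Stoneman, {\em Eventually stable quadratic polynomials over $\Q$}, New York J. Math. 26 (2020), 526--561.

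\bibitem{faltings} G. Faltings, {\em Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.

\bibitem{fr} J. Fari\~na-Asategui and S. Radi, {\em Fixed-point proportion of geometric iterated Galois groups}, arXiv:2601.16173.

\bibitem{fontaine} J.-M. Fontaine, {\em Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. 65 (1982), 379--409.

\bibitem{gt} R. Gottesman and K. Tang, {\em Quadratic recurrences with a positive density of prime divisors}, Int. J. Number Theory 6 (2010), 1027--1045.

\bibitem{gnt} C. Gratton, K. Nguyen and T. J. Tucker, {\em ABC implies primitive prime divisors in arithmetic dynamics}, Bull. Lond. Math. Soc. 45 (2013), 1194--1208.

\bibitem{hjm} S. Hamblen, R. Jones and K. Madhu, {\em The density of primes in orbits of $z^d+c$}, Int. Math. Res. Not. (2015), no. 7, 1924--1958.

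\bibitem{ht} M. Han and T. J. Tucker, {\em Finite index theorems for iterated Galois groups of preperiodic points for unicritical polynomials}, arXiv:2508.00266.

\bibitem{hasse} H. Hasse, {\em \"Uber die Dichte der Primzahlen $p$, f\"ur die eine vorgegebene ganzrationale Zahl $a \neq 0$ von gerader bzw. ungerader Ordnung mod $p$ ist}, Math. Ann. 166 (1966), 19--23.

\bibitem{jones} R. Jones, {\em The density of prime divisors in the arithmetic dynamics of quadratic polynomials}, J. Lond. Math. Soc. (2) 78 (2008), 523--544; arXiv:math/0612415.

\bibitem{jonesimg} R. Jones, {\em Fixed-point-free elements of iterated monodromy groups}, Trans. Amer. Math. Soc. 367 (2015), 2023--2049.

\bibitem{jl} R. Jones and A. Levy, {\em Eventually stable rational functions}, Int. J. Number Theory 13 (2017), 2299--2318.

\bibitem{lagarias} J. C. Lagarias, {\em The set of primes dividing the Lucas numbers has density $2/3$}, Pacific J. Math. 118 (1985), 449--461.

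\bibitem{mcdermott} J. McDermott, {\em Stable quadratic polynomials over $\Q(i)$}, arXiv:2606.25250.

\bibitem{odoni} R. W. K. Odoni, {\em On the prime divisors of the sequence $w_{n+1} = 1 + w_1 \cdots w_n$}, J. London Math. Soc. (2) 32 (1985), 1--11.

\bibitem{perucca} A. Perucca, {\em Prescribing valuations of the order of a point in the reductions of abelian varieties and tori}, J. Number Theory 129 (2009), 469--476.

\bibitem{schinzel} A. Schinzel, {\em On the congruence $a^x \equiv b \pmod p$}, Bull. Acad. Polon. Sci. 8 (1960), 307--309.

\bibitem{stoll} M. Stoll, {\em Galois groups over $\Q$ of some iterated polynomials}, Arch. Math. (Basel) 59 (1992), 239--244.

\end{thebibliography}

\end{document}
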